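\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bbm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\1}{\mathbbm{1}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Unique Ergodicity of Disordered Dual-Unitary Quantum Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Floquet circuits on an infinite chain of qudits, built from arbitrary interacting dual-unitary gates and dressed with arbitrarily weak quenched on-site disorder. We prove that, with probability one, \emph{every} initial state heats to infinite temperature. The absolute deviation of a local observable from its thermal value, averaged over $T$ periods, is $O((\log T)^{-1/8})$. The bound holds at each fixed position and is uniform over all states, including states tailored to the disorder. In particular the dynamics is uniquely ergodic: the trace is its only stationary state. The proof reads the circuit along the space direction, where dual unitarity makes a conditional entropy monotone. A state that stayed out of equilibrium would nearly saturate this monotonicity, and would then contain more information about the disorder than its qudits can store. We also show that a dual-unitary half-chain in an arbitrary state thermalises a generic finite system attached to it, and we deduce that every eigenstate of a long ring is locally thermal.
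\end{abstract}

\section{Introduction: Heating and unique ergodicity in driven many-body systems}

An interacting quantum spin chain under periodic driving is expected to absorb energy until it becomes locally indistinguishable from the infinite-temperature state \cite{DR,LDM}. The eigenstate thermalisation hypothesis (ETH) \cite{Deutsch,Srednicki}, in its strong form \cite{KIH}, suggests that generically no initial state escapes this fate. For an infinite chain the corresponding property is \emph{unique ergodicity}: the infinite-temperature state is the only stationary state. This does not follow from decay of correlations, as the periodic orbits of classical chaotic systems show. Quantum examples are known among shifts on algebras whose generators fail to commute at arbitrarily large distances \cite{NT,FM}. As far as we know, the property has not been proved for any finite-range unitary dynamics of a spin chain.

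Rigorous results on heating restrict either the state or the volume. Weak forms of ETH control most eigenstates, or most states of a basis \cite{Mori,Vikram}. In dual-unitary circuits \cite{BKP19}, thermalisation is known for a family of solvable matrix product states \cite{PBCP}, and ETH spectral functions have been computed \cite{FP}. Special dual-unitary circuits nevertheless have non-thermal stationary states despite being mixing \cite{scars}. For Clifford cellular automata, Kapustin and Radamovich \cite{KR}, extending \cite{GUWZ}, proved thermalisation at most times for generic product states and for short-range entangled states close to equilibrium. Very recently Tsuji \cite{Tsuji}, building on Ippoliti and Long \cite{IL}, constructed finite Clifford circuits in which all eigenstates are thermal, with exponentially small errors, so that all initial states thermalise. There the gates are selected for each length by an arithmetic condition on the whole chain, and the long-time average precedes the thermodynamic limit.

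In this paper we prove unique ergodicity, and thermalisation of all states on a time scale independent of the volume, for almost every realisation of a disordered dual-unitary circuit. The local dimension is arbitrary, and so are the dual-unitary gates, provided they are interacting. The observables are strictly local, with no average over space. The result therefore also excludes stationary states that are non-thermal only near one point.

The strategy comes from the computation of the spectral form factor by Bertini, Kos and Prosen \cite{BKP21}. They observed that disorder which is frozen in time is renewed at every step when the circuit is read along space. Dual unitarity makes the averaged spatial evolution non-expansive. Whatever survives many steps must saturate a chain of inequalities, and saturation reduces to an algebraic problem for the gates. We follow this scheme with a relative entropy in place of their Hilbert--Schmidt norm. The new difficulty is that the state may depend on the disorder, and we handle it by bounding the information about the disorder that the state can hold.

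Several other ingredients are borrowed. The entropy inequality is strong subadditivity for commuting squares (see \cite{GJL}), and its near-saturation is treated by the method of Petz \cite{Petz} and Carlen and Vershynina \cite{CV}. The information bound is of Holevo type \cite{Holevo}. We iterate a recovery map, as in \cite{LW}, and superpose the two orders of a pair of operations, as in \cite{switch}. Conditional entropies are also the basic tool of classical measure rigidity \cite{Rudolph,Pivato}, where one must in addition assume that the measure has positive entropy.

Section~\ref{sec:basic} sets up the model. The results are stated in Sec.~\ref{sec:main} and proved in Sec.~\ref{sec:proofs}. Section~\ref{sec:discussion} treats perturbations, the role of the hypotheses, and questions left open.

\section{Basic concepts}
\label{sec:basic}

\subsection{Floquet circuits on the infinite chain}

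Each site $x\in\mathbb Z$ carries a qudit of dimension $d\ge2$, with matrix algebra $M_d$. For $Q\subset\mathbb Z$, let $\A_Q$ be the algebra of operators with finite support contained in $Q$. A \emph{state} is a normalised positive linear functional on $\A_{\mathbb Z}$. The infinite-temperature state is the normalised trace $\tau$. We write $\tau_x$ and $\tau_{\le x}$ for the normalised partial traces over the site $x$ and over all sites $\le x$; the result acts as the identity on the traced sites. The operator norm is $\|\cdot\|$.

We fix a Hermitian basis $\sigma_0=\1,\sigma_1,\dots,\sigma_{d^2-1}$ of $M_d$ with $\tau(\sigma_a\sigma_b)=\delta_{ab}$. Since the adjoint representation of ${\rm SU}(d)$ is irreducible over $\mathbb C$, Burnside's theorem gives:
\begin{itemize}
\item[(B)] The maps $A\mapsto uAu^\dag$, $u\in{\rm SU}(d)$, span all linear maps of the space of traceless matrices.
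\end{itemize}

A circuit is a sequence of gates $U_x\in{\rm U}(d^2)$, with $U_x$ acting on the sites $x-1,x$. Its layers and its Heisenberg evolution are defined for all $n\in\mathbb Z$ by
\begin{equation}
\LL_n=\prod_{x\equiv n\ ({\rm mod}\ 2)}U_x,\qquad \alpha_0={\rm id},\qquad \alpha_{n+1}(A)=\alpha_n(\LL_n^\dag A\LL_n).
\end{equation}
Only finitely many gates contribute when $A$ is local. One period of the drive is $\alpha:=\alpha_2$, and $\alpha^t\circ\alpha_n=\alpha_{n+2t}$.

\subsection{The setting}

A unitary gate $G$ is \emph{dual-unitary} if the reshuffled matrix $\tilde G_{jl,ik}=G_{ij,kl}$ is also unitary \cite{BKP19}. Equivalently, for all $A,A'\in M_d$,
\begin{equation}
\tau\big(G^\dag(\1\otimes A)G(\1\otimes A')\big)=\tau(A)\tau(A')=\tau\big(G^\dag(A\otimes\1)G(A'\otimes\1)\big).
\label{eq:DU}
\end{equation}
We call $G$ \emph{interacting} if $G(M_d\otimes\1)G^\dag\neq\1\otimes M_d$, that is, if $G$ is not a SWAP up to single-site unitaries. Both properties pass to $G^\dag$.

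Let $\mathcal G$ be a finite set of interacting dual-unitary gates, and fix any sequence $G_x\in\mathcal G$. We consider the gates
\begin{equation}
U_x=(\1\otimes u_x)\,G_x\,(\1\otimes v_x),\qquad h_x:=(u_x,v_x)\in{\rm SU}(d)\times{\rm SU}(d).
\label{eq:model}
\end{equation}
The $h_x$ are independent, and their densities with respect to the Haar measure are bounded by a constant $\kappa$. For example, they may be uniform on an arbitrarily small ball around the identity. They are drawn once and do not change in time. Every site thus receives one random rotation between consecutive layers, as in the ensemble of \cite{BKP21}.

Below, $C$ and $c$ denote positive constants that depend only on $d,\mathcal G,\kappa$ and may change from line to line.

\subsection{Uniform thermalisation}

We measure the worst-case distance from equilibrium by
\begin{equation}
\Theta_T(O):=\sup_\omega\frac1T\sum_{t=0}^{T-1}\big|\omega(\alpha^t(O))-\tau(O)\big|.
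\label{eq:Theta}
\end{equation}
The supremum runs over all states and is taken after the gates have been drawn. The modulus is inside the sum, so a small $\Theta_T$ means that every state is nearly thermal at most individual times. Some averaging over time is unavoidable in a bound uniform in $\omega$, because $\|\alpha^t(O)-\tau(O)\1\|$ does not depend on $t$.

The function $\Theta_T$ is a seminorm. Covering a long time window by short ones gives $\Theta_{T'}\le2\Theta_T$ for $T'\ge T$. For Hermitian traceless $O$,
\begin{equation}
\Theta_T(O)=\max_{\boldsymbol\epsilon\in\{\pm1\}^T}\|S_{\boldsymbol\epsilon}\|,\qquad S_{\boldsymbol\epsilon}:=\frac1T\sum_{t=0}^{T-1}\epsilon_t\,\alpha^t(O).
\label{eq:signs}
\end{equation}

\subsection{Light rays and boundary channels}

We say that $Y$ has its \emph{left edge at $x$} if $Y\in\A_{\ge x}$ and $\tau_x(Y)=0$. Right edges are defined symmetrically. Equation~\eqref{eq:DU} is the familiar statement that edges move at the speed of light:
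\begin{itemize}
\item[(E)] If $U_x$ is dual-unitary and belongs to $\LL_n$, then conjugation by $\LL_n$ or by $\LL_n^\dag$ takes a left edge at $x$ to a left edge at $x-1$, and a right edge at $x-1$ to a right edge at $x$.
\end{itemize}

Next we define two channels on $\A_{\ge1}$,
\begin{equation}
\B_+(A)=\tau_0\big(\LL_1\LL_0A\LL_0^\dag\LL_1^\dag\big),\qquad \B_-(A)=\LL_0^\dag\,\tau_0\big(\LL_1^\dag A\LL_1\big)\LL_0 .
\end{equation}
They involve only the gates $U_x$ with $x\ge1$, preserve $\tau$, and are mutually adjoint with respect to $\tau$. They describe the right half-chain with a depolarising boundary, as in \cite{KPB}. By definition,
\[
A=\alpha(\B_+A)+\alpha_2(Y)=\alpha^{-1}(\B_-A)+\alpha_{-1}(Y'),
\]
where $Y,Y'$ are the parts removed by $\tau_0$. Iterating, we get for $O\in\A_{\ge1}$
\begin{equation}
O=\alpha^J(\B_+^JO)+\sum_{j=1}^J\alpha_{2j}(Y_j)=\alpha^{-J}(\B_-^JO)+\sum_{k=1}^J\alpha_{1-2k}(Y'_k).
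\label{eq:rays}
\end{equation}
The operators $Y_j,Y_k'$ have their left edge at $0$ and do not depend on the gates with $x\le0$. They satisfy $\|Y_j\|\le2\|\B_+^{j-1}O\|$ and $\|Y_k'\|\le2\|\B_-^{k-1}O\|$. We set
\begin{equation}
\Lambda(O):=\sum_{j\ge1}j\,\big(\|\B_+^{j-1}O\|+\|\B_-^{j-1}O\|\big).
\end{equation}
If $\Lambda(O)<\infty$, then $O$ is traceless and we may let $J\to\infty$ in \eqref{eq:rays}.

\section{Statement of the main results}
\label{sec:main}

\subsection{A disordered half-chain in an arbitrary state}
\label{sec:half}

We first take gates of the form \eqref{eq:model} for $x\le0$ only. The gates with $x\ge1$ are fixed and arbitrary, and need not be dual-unitary. In Lemmas~\ref{lem:budget}--\ref{lem:gate} the $h_x$ are Haar distributed. General distributions are recovered in Theorem~\ref{thm:half}.

On bounded random operators we use the trace $\av A:=\E\,\tau(A)$ and the relative entropy $D(\varrho\|\varsigma):=\av{\varrho\log\varrho-\varrho\log\varsigma}$. A state correlated with the disorder is described by a measurable function $\rho$ of $(h_x)_{x\le0}$, with values in $\A_Q$ for some finite $Q$, such that
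\begin{equation}
\av\rho=1,\qquad \tfrac12\le\rho\le e^B.
\label{eq:rho}
\end{equation}
After $n$ layers it becomes $\rho_n:=\alpha_n^{-1}(\rho)$. Let $\E_{\le x}$ be the average over all $h_y$ with $y\le x$. For $x\le0$ define
\begin{align}
\chi(x,n)&:=D\big(\E_{\le x}\tau_{\le x-1}\rho_n\,\big\|\,\E_{\le x}\tau_{\le x}\rho_n\big),\\
I(x,n)&:=D\big(\E_{\le x-1}\tau_{\le x}\rho_n\,\big\|\,\E_{\le x}\tau_{\le x}\rho_n\big).
\end{align}
Here $\log d-\chi(x,n)$ is the entropy of the qudit $x$, conditioned on the qudits and the disorder to its right. The quantity $I(x,n)$ measures what those qudits know about $h_x$. To the gate $U_x$ in the layer $n\equiv x$ we attach the \emph{defect}
\begin{equation}
\delta(x,n):=\big[\chi(x-1,n+1)-\chi(x,n)\big]+\big[\chi(x-1,n)-\chi(x,n+1)\big].
\label{eq:defect}
\end{equation}
The brackets are the changes of $\chi$ along the two light rays through the gate. We label gates by light-cone coordinates, $x=p-q$ and $n=p+q$, and let $\triangle_T$ be the set of gates with $0\le p\le q<T$.

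\begin{lemma}
\label{lem:budget}
Both brackets in \eqref{eq:defect} are non-negative, and
\begin{equation}
\sum_{\triangle_T}\delta(x,n)\le4T\log d,\qquad \sum_{\triangle_T}I(x,n)\le2TB.
\end{equation}
\end{lemma}

The triangle contains about $T^2/2$ gates. When $B=O(T)$, a typical gate therefore has a vanishing defect and bounded information.

The algebraic problem behind a vanishing defect is the following. For $G\in\mathcal G$, $h=(u,v)$ and $U=(\1\otimes u)G(\1\otimes v)$, put
\begin{equation}
e_a:=\1\otimes\sigma_a,\qquad e'_b:=U^\dag(\1\otimes\sigma_b)U.
\label{eq:e}
\end{equation}
By \eqref{eq:DU}, both $\{e_ae'_b\}$ and $\{e'_be_a\}$ are orthonormal bases of $M_d\otimes M_d$. They share the elements with $a=0$ or $b=0$. Let $\mathcal E$ be the space of complex arrays $(w_{ab})_{a,b\neq0}$. Let $\Gamma_h$ be the orthogonal projector in $\mathcal E\oplus\mathcal E$ onto the pairs $(w,w')$ with
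\begin{equation}
\sum_{a,b\neq0}w_{ab}\,e_ae'_b=\sum_{a,b\neq0}w'_{ab}\,e'_be_a .
\label{eq:exchange}
\end{equation}
The range of $\Gamma_h$ is the graph of a unitary map of $\mathcal E$.

\begin{lemma}
\label{lem:algebra}
No non-zero pair $(w,w')$ satisfies \eqref{eq:exchange} for all $h$. Moreover, the Haar averages $\mathbb T_k:=\int\Gamma_h^{\otimes k}\,{\rm d}h$ obey $\|\mathbb T_k\|\le Ck^{-c}$ for all $k\ge1$.
\end{lemma}

In words, $k$ solutions of \eqref{eq:exchange} reveal an amount of information about $h$ of order $\log k$. We shall see that a state with a small defect can be made to emit many such solutions, unless the two rays through the gate are uncorrelated. This leads to the central estimate.

\begin{lemma}
\label{lem:gate}
Let $Y,Y'$ be non-random operators with left edge at $0$. Let $p\le q$, $x=p-q$ and $n=p+q$. If $\delta\in(0,\frac12]$ and $\delta(x,n)\le\delta$, then
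\begin{equation}
\big|\av{\rho\;\alpha_{2p}(Y)\,\alpha_{2q+1}(Y')}\big|\le C\,\|Y\|\,\|Y'\|\left(\frac{1+I(x,n)}{\log(1/\delta)}\right)^{1/4}.
\end{equation}
\end{lemma}

By \eqref{eq:rays}, these correlations control $\av{\rho S_{\boldsymbol\epsilon}^2}$. It will follow that the eigenvalues of $S_{\boldsymbol\epsilon}$ of order one make up a mean fraction at most $e^{-cT\log T}$ of its spectrum. Since $S_{\boldsymbol\epsilon}$ acts on a space of dimension $e^{O(T)}$, typically there are none.

\begin{theorem}
\label{thm:half}
Let the gates with $x\le0$ be distributed as in \eqref{eq:model}, and let those with $x\ge1$ be arbitrary and fixed. For every Hermitian $O\in\A_{[1,\ell]}$ with $\Lambda(O)<\infty$ and every $T\ge2$,
\begin{equation}
\mathbb P\Big[\Theta_T(O)>C\,\Lambda(O)\,(\log T)^{-1/8}\Big]\le d^{\ell}e^{-T}.
\end{equation}
\end{theorem}

\subsection{Unique ergodicity and its consequences}

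When the right half is also of the form \eqref{eq:model}, the condition on $\Lambda$ holds automatically.

\begin{lemma}
\label{lem:decay}
Let all gates be distributed as in \eqref{eq:model}. For every $\ell$ there are $C_\ell,c_\ell>0$, depending only on $\ell,d,\mathcal G,\kappa$, such that $\E\|\B_\pm^jO\|\le C_\ell e^{-c_\ell j}\|O\|$ for all traceless $O\in\A_{[1,\ell]}$ and all $j\ge0$.
\end{lemma}

Together with Theorem~\ref{thm:half}, this gives our main result.

\begin{theorem}
\label{thm:main}
Let all gates be distributed as in \eqref{eq:model}. For every finite interval $Q$ there is a random variable $C_Q$, with mean bounded in terms of $|Q|,d,\mathcal G,\kappa$ only, such that almost surely
\begin{equation}
\sup_\omega\frac1T\sum_{t=0}^{T-1}\big|\omega(\alpha^t(O))-\tau(O)\big|\le\frac{C_Q\,\|O\|}{(\log T)^{1/8}}\qquad\text{for all }O\in\A_Q,\ T\ge2.
\label{eq:main}
\end{equation}
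In particular, almost surely $\tau$ is the only state invariant under $\alpha$, or under any power $\alpha^k$ with $k\ge1$.
\end{theorem}

Thus the infinite circuit has no non-equilibrium steady state and no time-periodic state other than $\tau$. Since \eqref{eq:main} involves finite times only, it also applies to finite systems. Form a ring of $2L$ sites from the gates $U_x$, $-L<x\le L$, by identifying the sites $-L$ and $L$. Let $\Theta^{(L)}_T$ be the analogue of \eqref{eq:Theta} on this ring.

\begin{corollary}
\label{cor:ring}
Almost surely, for all $L\ge8$, all intervals $Q\subset[-L/2,L/2]$, all $O\in\A_Q$ and all $T\ge2$,
\[
\Theta^{(L)}_T(O)\le2C_Q\|O\|\,\big(\log\min\{T,\lfloor L/4\rfloor\}\big)^{-1/8}.
\]
Moreover, every orthonormal eigenbasis $\{\psi_i\}$ of the Floquet operator of the ring satisfies
\[
\max_{i,j}\big|\langle\psi_i|O|\psi_j\rangle-\delta_{ij}\tau(O)\big|\le2C_Q\|O\|\,\big(\log\lfloor L/4\rfloor\big)^{-1/8}.
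\]
\end{corollary}

Finally, Theorem~\ref{thm:half} covers systems that are not dual-unitary. Kos, Prosen and Bertini \cite{KPB} showed that a dual-unitary circuit prepared in a solvable state acts as a Markovian bath on a finite system. With disorder, the bath thermalises the system without any preparation.

\begin{corollary}
\label{cor:bath}
Let the gates with $x\le0$ be distributed as in \eqref{eq:model}, let $U_1,\dots,U_\ell$ be arbitrary, and cut the chain by setting $U_{\ell+1}=\1$. Exactly one of the following holds.
\begin{itemize}
\item[(i)] There are $\phi\in\mathbb R$ and a non-zero traceless $A\in\A_{[1,\ell]}$ with $\alpha(A)=e^{i\phi}A$.
\item[(ii)] Almost surely, $\sup_{T\ge2}(\log T)^{1/8}\,\Theta_T(O)<\infty$ for all $O\in\A_{[1,\ell]}$.
\end{itemize}
Case (ii) holds for Haar-almost every $(U_1,\dots,U_\ell)\in{\rm U}(d^2)^\ell$.
\end{corollary}

\section{Proofs}
\label{sec:proofs}

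In Secs.~\ref{sec:pbudget}--\ref{sec:pstab} we write $\|A\|_1=\av{|A|}$ and $\|A\|_2=\av{A^\dag A}^{1/2}$. We use the data-processing inequality: $D$ does not increase under trace-preserving conditional expectations or under measurements \cite{OP}. We also use
\begin{equation}
\|AA^\dag-A'A'^\dag\|_1\le\|A-A'\|_2\,\big(\|A\|_2+\|A'\|_2\big),
\label{eq:CS}
\end{equation}
and the bound $A\le d^2\tau_x(A)$ for $A\ge0$. The latter holds because $\tau_x$ is the average of the $d^2$ conjugations by Weyl matrices, one of which is the identity.

\subsection{Proof of Lemma~\ref{lem:budget}}
\label{sec:pbudget}

Fix a gate $(x,n)$ with $x\le0$, write $h=h_x$, and let $e_a,e'_b$ be the operators \eqref{eq:e} for $U=U_x$, placed on the sites $x-1,x$. Let $\mathcal R$ be the algebra of bounded functions of $h_x,\dots,h_0$ with values in $\A_{[x+1,x']}$. Here $x'$ lies to the right of all supports that occur below. Let $\bar{\mathcal R}\subset\mathcal R$ consist of the functions that do not depend on $h$.

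A bounded function of $h_x,\dots,h_0$ with values in $\A_{[x-1,x']}$ has a unique expansion
\begin{equation}
A=\sum_{a,b}e_ae'_bR_{ab},\qquad R_{ab}\in\mathcal R,\qquad \|A\|_2^2=\sum_{a,b}\|R_{ab}\|_2^2 .
\label{eq:expansion}
\end{equation}
Consider the subalgebras $\mathcal C=\sum_ae_a\mathcal R$ and $\mathcal C'=\sum_be'_b\mathcal R$. The conditional expectations onto $\mathcal C$, $\mathcal C'$ and $\mathcal R$ keep the terms of \eqref{eq:expansion} with $b=0$, with $a=0$, and with $a=b=0$, respectively. In particular, the composition of the first two is the third. Define $\bar{\mathcal C},\bar{\mathcal C}'$ in the same way from $\bar{\mathcal R}$. The conditional expectations onto the barred algebras also average the coefficients $R_{ab}$ over $h$.

Let $\varrho:=\E_{\le x-1}\tau_{\le x-2}\rho_n$. Denote its conditional expectations onto $\mathcal C,\mathcal C',\mathcal R$ by $\varrho_1,\varrho_1',\varrho_0$, and those onto the barred algebras by $\bar\varrho_1,\bar\varrho_1',\bar\varrho_0$. Then $I(x,n)=D(\varrho_0\|\bar\varrho_0)$, and
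\begin{align}
\chi(x-1,n+1)&=D(\varrho\|\varrho_1')\ge D(\varrho_1\|\varrho_0)\ge D(\bar\varrho_1\|\bar\varrho_0)=\chi(x,n),\label{eq:chain1}\\
\chi(x-1,n)&=D(\varrho\|\varrho_1)\ge D(\varrho_1'\|\varrho_0)\ge D(\bar\varrho_1'\|\bar\varrho_0)=\chi(x,n+1).\label{eq:chain2}
\end{align}
The inequalities are data processing, for $\mathcal C\supset\bar{\mathcal C}$ in the first line and for $\mathcal C'\supset\bar{\mathcal C}'$ in the second. The equalities at time $n$ are the definitions. For those at time $n+1$, factor $\LL_n$ into a unitary on the sites $\le x-2$, the gate $U_x$, and a unitary $W$ on the sites $>x$. The first factor disappears under $\tau_{\le x-2}$, so
\[
\E_{\le x-1}\tau_{\le x-2}\rho_{n+1}=(U_x\otimes W)\,\varrho\,(U_x\otimes W)^\dag.
\]
Since $W$ does not depend on $h$, and $U_xe'_bU_x^\dag=\1\otimes\sigma_b$, the equalities follow from the unitary invariance of $D$. Hence both brackets in \eqref{eq:defect} are non-negative.

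The first bracket telescopes when summed over $q$ at fixed $p$, and the second when summed over $p$ at fixed $q$. The bound $A\le d^2\tau_x(A)$ gives $0\le\chi\le2\log d$. Each of these $2T$ sums is therefore at most $2\log d$.

Finally, data processing gives
\[
I(x,n)\le D(\E_{\le x-1}\rho_n\|\E_{\le x}\rho_n)=D(\E_{\le x-1}\rho_n\|\1)-D(\E_{\le x}\rho_n\|\1).
\]
Both terms on the right lie in $[0,B]$ by \eqref{eq:rho}. Thus $\sum_{x\le0}I(x,n)\le B$ for each $n$, and $\triangle_T$ meets fewer than $2T$ layers. \qed

\subsection{Proof of Lemma~\ref{lem:algebra}}

Suppose that $(w,w')\ne0$ satisfies \eqref{eq:exchange} for all $h$. Then $\|w\|=\|w'\|\neq0$. Write $e(A)=\1\otimes A$ and $e'(A)=G^\dag(\1\otimes A)G$. Conjugating \eqref{eq:exchange} by $\1\otimes v$ gives
\[
\sum_{a,b\ne0}w_{ab}\,e(v\sigma_av^\dag)\,e'(u^\dag\sigma_bu)=\sum_{a,b\ne0}w'_{ab}\,e'(u^\dag\sigma_bu)\,e(v\sigma_av^\dag)
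\]
for all $u,v$. By (B), applied to $u$ and to $v$, the pair $(Fw,Fw')$ satisfies \eqref{eq:exchange} at $h=(\1,\1)$ for every linear map $F$ of $\mathcal E$. Take $F=|z\rangle\langle w|$ with $z$ arbitrary. With $\lambda=\langle w|w'\rangle/\|w\|^2$ we obtain
\[
e(A)e'(A')=\lambda\,e'(A')e(A)\qquad\text{for all traceless }A,A'.
\]
Clearly $\lambda\neq0$. The clock matrix, the shift matrix and their product are traceless unitaries, and using them as $A$ gives $\lambda^2=\lambda$. So $\lambda=1$, and $G^\dag(\1\otimes M_d)G$ commutes with $\1\otimes M_d$. It then equals $M_d\otimes\1$, which is impossible for an interacting gate. This proves the first claim.

Since $\mathcal E$ is finite-dimensional, there is a finite number $N$ of projectors $\Gamma_h$ whose ranges intersect trivially. Their product has norm less than one. For variable $g_1,\dots,g_N\in{\rm SU}(d)^2$ set $A=\Gamma_{g_1}\cdots\Gamma_{g_N}$ and $f=\det(\1-A^\dag A)$. The function $f$ is real-analytic and not identically zero, and $0\le f\le1-\|A\|^2$.

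A non-zero real-analytic function on a compact connected manifold satisfies ${\rm vol}\{|f|\le\varepsilon\}\le C\varepsilon^c$. Indeed, by the Weierstrass preparation theorem it is locally a non-vanishing function times a monic polynomial in one coordinate. As $\mathbb T_k$ is Hermitian,
\[
\|\mathbb T_k\|^N=\|\mathbb T_k^N\|\le\int\|A\|^k\,{\rm d}g_1\cdots{\rm d}g_N\le\int e^{-kf/2}\,{\rm d}g_1\cdots{\rm d}g_N\le Ck^{-c/2}+e^{-\sqrt k/2}.
\]
The constants are uniform in $G$ because $\mathcal G$ is finite. \qed

\subsection{Proof of Lemma~\ref{lem:gate}}

We need a stability estimate for data processing whose constant does not depend on the number of qudits. It is a variant of the bound in \cite{CV}, and we prove it in Sec.~\ref{sec:pstab}.

\begin{lemma}
\label{lem:stab}
Let $\varrho,\varsigma$ be positive random operators, bounded and with bounded inverses, such that $\av\varrho=\av\varsigma=1$ and $\varrho\le d^2\varsigma$. Let $\hat\varrho,\hat\varsigma$ be their images under a trace-preserving conditional expectation. If $\delta\in(0,\frac12]$ and $D(\varrho\|\varsigma)-D(\hat\varrho\|\hat\varsigma)\le\delta$, then
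\[
\big\|\varrho^{1/2}-\hat\varrho^{1/2}\hat\varsigma^{-1/2}\varsigma^{1/2}\big\|_2\le C\delta^{1/4}.
\]
\end{lemma}

We keep the notation of Sec.~\ref{sec:pbudget}, take $\|Y\|=\|Y'\|=1$, and set
\[
\eta:=\delta^{1/4},\qquad \beta:=\frac{1+I(x,n)}{\log(1/\delta)}.
\]
The correlation to be estimated is at most $1$. We may therefore assume that $\beta$, and hence $\delta$, is smaller than a fixed constant.

\medskip\noindent\emph{Step 1: reduction to one gate.}
By (E), used $q-p$ times, the operators $X:=\alpha_n^{-1}\alpha_{2p}(Y)$ and $X'':=\alpha_{n+1}^{-1}\alpha_{2q+1}(Y')$ have their left edge at $x$. They depend on the disorder only through $h_{x+1},\dots,h_0$. With $X':=\LL_n^\dag X''\LL_n$ we thus have $X\in\sum_{a\neq0}e_a\mathcal R$ and $X'\in\sum_{b\neq0}e'_b\mathcal R$. Consequently
\begin{equation}
\av{\rho\;\alpha_{2p}(Y)\alpha_{2q+1}(Y')}=\av{\varrho XX'},\qquad \av{ZXX'}=0\quad\text{for }Z\in\mathcal C+\mathcal C'.
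\label{eq:orth}
\end{equation}

\medskip\noindent\emph{Step 2: consequences of near-saturation.}
Define
\[
\xi:=\varrho_0^{1/2},\qquad K:=\bar\varrho_1^{1/2}\bar\varrho_0^{-1/2}=\sum_ae_aK_a,\qquad K':=(\bar\varrho_1')^{1/2}\bar\varrho_0^{-1/2}=\sum_be'_bK'_b.
\]
The coefficients $K_a,K'_b$ lie in $\bar{\mathcal R}$, so they do not depend on $h$. Since $K^\dag K=\bar\varrho_0^{-1/2}\bar\varrho_1\bar\varrho_0^{-1/2}$, we have $\|K\|\le d$ and $\sum_aK_a^\dag K_a=\1$, and likewise for $K'$. Thus $\Phi(A)=\sum_aK_aAK_a^\dag$ and $\Phi'(A)=\sum_bK'_bAK_b'^\dag$ are trace-preserving channels on $\mathcal R$.

In each of \eqref{eq:chain1} and \eqref{eq:chain2}, apply Lemma~\ref{lem:stab} to the first and third relative entropies, and also to the second and third. This bounds the four quantities
\[
\|\varrho^{1/2}-K(\varrho_1')^{1/2}\|_2,\quad\|\varrho_1^{1/2}-K\xi\|_2,\quad\|\varrho^{1/2}-K'\varrho_1^{1/2}\|_2,\quad\|(\varrho_1')^{1/2}-K'\xi\|_2
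\]
by $C\eta$. We draw three conclusions. First, $\varrho^{1/2}$ is close to both $KK'\xi$ and $K'K\xi$, so
\begin{equation}
\|\varrho^{1/2}-KK'\xi\|_2\le C\eta,\qquad\|[K,K']\xi\|_2\le C\eta.
\label{eq:a}
\end{equation}
Second, \eqref{eq:CS} gives $\|K\varrho_0K^\dag-\varrho_1\|_1\le C\eta$. Taking the conditional expectation onto $\mathcal R$, and doing the same for $K'$, we find
\begin{equation}
\|\Phi(\varrho_0)-\varrho_0\|_1\le C\eta,\qquad\|\Phi'(\varrho_0)-\varrho_0\|_1\le C\eta.
\label{eq:b}
\end{equation}
Third, $K\xi$ is close to a Hermitian operator, so $\|K_a\xi-\xi K_a^\dag\|_2\le C\eta$. The $K_a$ are contractions. By induction, $K_{a_1}\cdots K_{a_j}\xi$ is then within $Cj\eta$ of $\xi K_{a_1}^\dag\cdots K_{a_j}^\dag$. Combining this with \eqref{eq:a} gives
\begin{equation}
\|[K,K']K_{a_1}\cdots K_{a_j}\xi\|_2\le C(j+1)\eta.
\label{eq:c}
\end{equation}

\medskip\noindent\emph{Step 3: extracting information about $h$.}
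We claim that
\begin{equation}
\nu:=\sum_{a,b\neq0}\|K'_bK_a\xi\|_2^2\le C\beta.
\label{eq:nu}
\end{equation}
Introduce a probe with Hilbert space $\mathbb C^{d^4}\oplus\mathbb C^{d^4}\supset\mathcal E\oplus\mathcal E$, the coordinates of each summand being labelled by all pairs $(a,b)$. The column
\[
V:=2^{-1/2}\big((K_aK'_b)_{a,b}\,,\,(K'_bK_a)_{a,b}\big)
\]
satisfies $V^\dag V=\1$. It is an isometry from the qudits to the right of $x$ into those qudits and one probe, and it does not depend on $h$. Discarding the probe gives the channel $\Psi=(\Phi\Phi'+\Phi'\Phi)/2$.

Let $m=\lceil\eta^{-1/5}\rceil$, and apply $V$ successively $m^2$ times. Measure each of the $m^2$ probes with three orthogonal projectors: $\Gamma_h$ (outcome \emph{good}), its complement in $\mathcal E\oplus\mathcal E$ (\emph{bad}), and the projector $\Pi$ onto $(\mathcal E\oplus\mathcal E)^\perp$ (\emph{void}). Accept if no outcome is bad and at least $m$ are good. This test is an element $0\le E\le\1$ of $\mathcal R$. We compare $\theta:=\av{\varrho_0E}$ with $\bar\theta:=\av{\bar\varrho_0E}$.

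For the input $\bar\varrho_0$, the state of the probes does not depend on $h$. We may then average the accepting projector over $h$, which gives $\sum_{|S|\ge m}(\mathbb T_{|S|})_S\otimes\Pi^{\otimes S^c}$. The sum runs over sets $S$ of probes, and its terms act on mutually orthogonal subspaces. By Lemma~\ref{lem:algebra},
\[
\bar\theta\le Cm^{-c}.
\]

For the input $\varrho_0$, the first outcome is non-void with probability at least $\nu/2$. The squared distance of a pair $(w,w')$ from the graph of a unitary $W$ is $\frac12\|Ww-w'\|^2$. Hence the first outcome is bad with probability
\[
\frac14\Big\|\sum_{a,b\neq0}\big(e_ae'_bK_aK'_b-e'_be_aK'_bK_a\big)\xi\Big\|_2^2\le\frac14\|[K,K']\xi\|_2^2\le C\eta^2 .
\]
Here we used that the sum is the component of $[K,K']\xi$ orthogonal to $\mathcal C+\mathcal C'$. The marginal law of the $j$-th outcome is obtained by replacing $\varrho_0$ with $\Psi^{j-1}(\varrho_0)$. By \eqref{eq:b}, it differs from the law of the first by at most $Cj\eta$.

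Some outcome is therefore bad with probability at most $Cm^4\eta\le C/m$. The number of non-void outcomes is at most $m^2$ and has mean at least $m^2(\nu/2-Cm^2\eta)$. So it is at least $m$ with probability at least $\nu/2-C/m$. Altogether,
\[
\theta\ge\nu/2-C/m.
\]
Data processing for the test gives $I(x,n)=D(\varrho_0\|\bar\varrho_0)\ge\theta\log(1/\bar\theta)-\log2$. For small $\delta$ we have $\log(1/\bar\theta)\ge c\log(1/\delta)$ and $1/m\le C\beta$. This proves \eqref{eq:nu}.

\medskip\noindent\emph{Step 4: splitting the state.}
For $A\in\mathcal R$ let $F(A):=\av{KK'AK'^\dag K^\dag XX'}$. Then $|F(A)|\le C\|A\|_1$, and \eqref{eq:CS} and \eqref{eq:a} give
\begin{equation}
|\av{\varrho XX'}-F(\varrho_0)|\le C\eta.
\label{eq:F}
\end{equation}
For $\zeta\in\mathcal R$ put $r(\zeta)^2=\sum_{a\neq0}\|K_a\zeta\|_2^2$ and $r'(\zeta)^2=\sum_{b\neq0}\|K'_b\zeta\|_2^2$. By \eqref{eq:expansion}, $KK'\zeta$ is at distance $r'(\zeta)$ from $KK'_0\zeta\in\mathcal C$. Similarly, it is within $r(\zeta)+\|[K,K']\zeta\|_2$ of $K'K_0\zeta\in\mathcal C'$. All three operators have $2$-norm at most $\|\zeta\|_2$. From \eqref{eq:CS} and \eqref{eq:orth} we obtain
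\begin{equation}
|F(\zeta\zeta^\dag)|\le2\|\zeta\|_2\,\min\big\{r'(\zeta),\ r(\zeta)+\|[K,K']\zeta\|_2\big\}.
\label{eq:min}
\end{equation}
It remains to split $\varrho_0$ into pieces on which either $r$ or $r'$ is small.

Let $J=\lceil\beta^{-1/2}\rceil$. Since $J\le2\sqrt{\log(1/\delta)}$, we have $J^3\eta\le C$. The identity $r(K_0^j\xi)^2=\|K_0^j\xi\|_2^2-\|K_0^{j+1}\xi\|_2^2$ shows that there is $0\le j_0<J$ for which $\zeta_*:=K_0^{j_0}\xi$ obeys $r(\zeta_*)^2\le1/J$.

By \eqref{eq:b}, $\varrho_0$ equals $K_0\varrho_0K_0^\dag+\sum_{a\neq0}K_a\varrho_0K_a^\dag$ up to an error $C\eta$ in $\|\cdot\|_1$. Use this relation $j_0$ times, each time in the first term. The result is
\begin{equation}
\Big\|\varrho_0-\zeta_*\zeta_*^\dag-\sum_{0\le j<j_0}\sum_{a\neq0}\zeta_{ja}\zeta_{ja}^\dag\Big\|_1\le CJ\eta,\qquad\zeta_{ja}:=K_0^jK_a\xi.
\label{eq:split}
\end{equation}
Taking the trace gives $\sum_{j,a}\|\zeta_{ja}\|_2^2\le C$.

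For any $\zeta\in\mathcal R$, the operator $[K_0,K'_b]\zeta$ is the coefficient of $e'_b$ in the expansion \eqref{eq:expansion} of $[K,K']\zeta$. Thus \eqref{eq:c} lets us commute $K'_b$ through the factors $K_0$ of $\zeta_{ja}$, at a cost $CJ\eta$ each. Hence $\|K'_b\zeta_{ja}\|_2\le\|K'_bK_a\xi\|_2+CJ^2\eta$, and
\[
\sum_{j,a}r'(\zeta_{ja})^2\le CJ\big(\nu+J^4\eta^2\big).
\]
Insert \eqref{eq:split} into $F$. For $\zeta_*$ use the second bound in \eqref{eq:min}, together with \eqref{eq:c}. For the $\zeta_{ja}$ use the first bound, together with the Cauchy--Schwarz inequality. With \eqref{eq:nu} we find
\[
|F(\varrho_0)|\le C\big(J^{-1/2}+\sqrt{J\nu}+J^{5/2}\eta\big)\le C\beta^{1/4}.
\]
Since also $\eta\le C\beta^{1/4}$, the lemma follows from \eqref{eq:orth} and \eqref{eq:F}. \qed

\subsection{Proof of Lemma~\ref{lem:stab}}
\label{sec:pstab}

On the Hilbert space of random operators with inner product $(A,A')=\av{A^\dag A'}$, let $\Delta A=\varrho A\varsigma^{-1}$ and $\Omega=\varsigma^{1/2}$. Define $\hat\Delta$ and $\hat\Omega$ in the same way on the subalgebra. The map $W:A\hat\varsigma^{1/2}\mapsto A\varsigma^{1/2}$, for $A$ in the subalgebra, is an isometry with $W\hat\Omega=\Omega$. It satisfies $W^\dag\Delta W=\hat\Delta$, because $(A\varsigma^{1/2},\Delta(A\varsigma^{1/2}))=\av{A^\dag\varrho A}=\av{A^\dag\hat\varrho A}$. For $z>0$ set
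\[
w_z=z(\Delta+z)^{-1}\Omega-zW(\hat\Delta+z)^{-1}\hat\Omega,\qquad\gamma_z=(\Omega,(\Delta+z)^{-1}\Omega)-(\hat\Omega,(\hat\Delta+z)^{-1}\hat\Omega).
\]
Expanding the quadratic form gives $(w_z,(\Delta+z)w_z)=z^2\gamma_z$. As $\Delta\ge0$, this implies $\|w_z\|_2^2\le z\gamma_z$.

We have $D(\varrho\|\varsigma)=(\Omega,\Delta\log\Delta\,\Omega)$ and $(\Omega,\Delta\Omega)=(\Omega,\Omega)=1$, and the same with hats. The formula $\lambda\log\lambda=\int_0^\infty\big(\frac\lambda{1+z}-1+\frac z{\lambda+z}\big){\rm d}z$ therefore yields
\[
\int_0^\infty\|w_z\|_2^2\,{\rm d}z\le\int_0^\infty z\gamma_z\,{\rm d}z=D(\varrho\|\varsigma)-D(\hat\varrho\|\hat\varsigma)\le\delta.
\]
Clearly $\|w_z\|_2\le2$. We can also write $w_z=-\Delta(\Delta+z)^{-1}\Omega+W\hat\Delta(\hat\Delta+z)^{-1}\hat\Omega$. Since $\|\Delta\Omega\|_2^2=\av{\varrho\varsigma^{-1}\varrho}\le d^2$, and likewise with hats, this shows that $\|w_z\|_2\le2d/z$. Finally, the formula $\lambda^{1/2}=\frac1\pi\int_0^\infty z^{-1/2}\frac\lambda{\lambda+z}{\rm d}z$ gives
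\[
\varrho^{1/2}-\hat\varrho^{1/2}\hat\varsigma^{-1/2}\varsigma^{1/2}=\Delta^{1/2}\Omega-W\hat\Delta^{1/2}\hat\Omega=-\frac1\pi\int_0^\infty z^{-1/2}w_z\,{\rm d}z.
\]
Split the integral at $z=\delta$ and $z=1/\delta$, and use the Cauchy--Schwarz inequality in the middle range. Its norm is at most $4\sqrt\delta+\sqrt{2\delta\log(1/\delta)}+4d\sqrt\delta\le C\delta^{1/4}$. \qed

\subsection{Proof of Theorem~\ref{thm:half}}

Write $\Lambda=\Lambda(O)$. Since $\Theta_T(O)\le\|O\|\le\Lambda$, we may assume $O\ne0$ and $T\ge4$. Suppose first that the disorder is Haar distributed. Let $\rho$ satisfy \eqref{eq:rho}, and put $\gamma=\big((1+B/T)/\log T\big)^{1/4}$.

By Lemma~\ref{lem:budget}, at most $4T^{3/2}\log d$ gates of $\triangle_T$ have a defect larger than $T^{-1/2}$. For these gates we bound the correlation in Lemma~\ref{lem:gate} by $\|Y\|\|Y'\|$. For the others we apply that lemma with $\delta=T^{-1/2}$. H\"older's inequality and Lemma~\ref{lem:budget} give $\sum_{\triangle_T}(1+I)^{1/4}\le T^{3/2}(T^2+2TB)^{1/4}$. Hence
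\begin{equation}
\sum_{0\le p\le q<T}\big|\av{\rho\;\alpha_{2p}(Y)\alpha_{2q+1}(Y')}\big|\le C\,\|Y\|\,\|Y'\|\,T^2\gamma.
\label{eq:triangle}
\end{equation}

For $0\le s<t<T$, use \eqref{eq:rays} to expand the earlier operator forwards and the later one backwards:
\[
\alpha^s(O)\,\alpha^t(O)=\sum_{j,k\ge1}\alpha_{2(s+j)}(Y_j)\,\alpha_{2(t-k)+1}(Y'_k).
\]
Fix $j,k$. The pairs $(s,t)$ with $t-s\ge j+k$ map injectively to gates $(p,q)=(s+j,t-k)$ of $\triangle_T$. There are at most $(j+k)T$ other pairs. So, for every choice of signs in \eqref{eq:signs},
\begin{equation}
\av{\rho S_{\boldsymbol\epsilon}^2}\le\frac{\|O\|^2}T+2\sum_{j,k\ge1}\|Y_j\|\,\|Y_k'\|\Big(C\gamma+\frac{j+k}T\Big)\le C\Lambda^2\gamma.
\label{eq:second}
\end{equation}

Now fix the signs and a number $\lambda>0$. Let $P$ be the spectral projector of $|S_{\boldsymbol\epsilon}|$ for the interval $(\lambda\Lambda,\infty)$, and let $\mu=\av P$. If $\mu>0$, then $\rho=(\1+P/\mu)/2$ satisfies \eqref{eq:rho} with $B=\log(1/\mu)$, and $\av{\rho S_{\boldsymbol\epsilon}^2}\ge\lambda^2\Lambda^2/2$. Comparison with \eqref{eq:second} gives
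\begin{equation}
\mu\le\exp\big(T-c\lambda^8\,T\log T\big).
\label{eq:superexp}
\end{equation}

The operator $S_{\boldsymbol\epsilon}$ acts on at most $\ell+4T$ sites, so $P\neq0$ implies $\tau(P)\ge d^{-\ell-4T}$. The event $\|S_{\boldsymbol\epsilon}\|>\lambda\Lambda$ thus has Haar probability at most $d^{\ell+4T}\mu$. It involves at most $2T$ of the variables $h_x$, $x\le0$. Under the actual distribution its probability is therefore larger by at most a factor $\kappa^{2T}$. Summing over the signs,
\[
\mathbb P\big[\Theta_T(O)>\lambda\Lambda\big]\le d^\ell\,(2e\kappa^2d^4)^T\,e^{-c\lambda^8T\log T}.
\]
The choice $\lambda=C(\log T)^{-1/8}$ with $C$ large completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:decay}}

Here $\|A\|_2^2=\tau(A^\dag A)$, without an average. We may take $\ell$ even. Conjugation by $\LL_0$ preserves $\A_{[1,\ell]}$, and it turns $\B_-$ into the channel $\B_+$ of the circuit with gates $U_x^\dag$. That circuit is again of the form \eqref{eq:model}, so it suffices to treat $\B_+$.

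Define $O_0=O$ and $O_{n+1}=\tau_{n+1}(\LL_nO_n\LL_n^\dag)$. By induction $O_n\in\A_{[n+1,n+\ell]}$, and $\|O_n\|_2$ is non-increasing. The part discarded in forming $O_n$ has its left edge at $n$ at time $n$. By (E), at time $2j$ this edge is at $2n-2j$, which is $\le0$ when $n\le j$. Equation~\eqref{eq:rays} and (E) also give $\B_+^jO=\tau_{\le0}\alpha^{-j}(O)$. Therefore
\begin{equation}
\|\B_+^jO\|=\|\tau_{\le0}\,\alpha_{2j}^{-1}\alpha_j(O_j)\|\le\|O_j\|\le d^{\ell/2}\|O_j\|_2 .
\label{eq:window}
\end{equation}

Let $N=2\ell+2$ and $y=\ell+1$. We claim that, for any non-zero traceless $O$ and any $h_1,\dots,h_\ell$, some choice of $h_y,\dots,h_{\ell+N}$ gives $\|O_N\|_2<\|O\|_2$. Suppose not. Then nothing is ever discarded, and for all choices
\begin{equation}
O_n=\alpha_n^{-1}(O)\in\A_{[n+1,n+\ell]},\qquad 0\le n\le N.
\label{eq:soliton}
\end{equation}

Let $n$ be the first time at which $O_n\notin\A_{<y}$. By \eqref{eq:soliton} we have $n\le\ell$, and the layer $\LL_{n-1}$ contains $U_y$. Up to this time $v_y$ has acted only on the identity, and so has $u_y$, except in the last step. Thus $n$ does not depend on $h_y,h_{y+1},\dots$, and $O_n=u_yAu_y^\dag$. Here $A\in\A_{\le y}$ does not depend on these variables either, and it acts non-trivially on the site $y$.

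The next layer contains $U_{y+1}$. Suppose that $O_{n+1}$ acted trivially on $y$ for every $u_y$. Applying a suitable linear functional to the sites $<y$ of $A$, we would find a non-scalar $A'\in M_d$ with
\[
G_{y+1}(uA'u^\dag\otimes\1)G_{y+1}^\dag\in\1\otimes M_d\qquad\text{for all }u\in{\rm SU}(d).
\]
By (B), the gate $G_{y+1}$ would not be interacting. So we can fix all variables except $v_y$ in such a way that $Z:=O_{n+1}$ acts non-trivially on $y$. Note that $Z$ does not depend on $v_y$.

By \eqref{eq:soliton}, $O_{n+1+\ell}$ commutes with $w$ and $w^\dag$, where $w$ is a traceless unitary on the site $1$. Hence $Z$ commutes with the unitary $X=\alpha_{n+1}^{-1}\alpha_{n+1+\ell}(w)$ and with its adjoint. By (E), the gates $U_2,\dots,U_y$ carry the right edge of $w$ to $y$, and $U_y$ acts only in the last of these $\ell$ steps. Therefore
\[
X=\sum_{a\neq0}X_a\otimes v_y^\dag\sigma_av_y,\qquad\sum_{a\neq0}X_a^\dag X_a=\tau_y(X^\dag X)=\1,
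\]
with $X_a\in\A_{<y}$ independent of $v_y$. Vary $v_y$ and use (B). It follows that $Z$ commutes with $X_a\otimes\sigma_b$ and $X_a^\dag\otimes\sigma_b$ for all $a,b\neq0$. It then commutes with $\sum_aX_a^\dag X_a\otimes\sigma_b\sigma_{b'}=\1\otimes\sigma_b\sigma_{b'}$ for all $b,b'\neq0$. Products of two traceless matrices span $M_d$, so $Z$ acts trivially on $y$. This contradiction proves the claim.

Normalise $\|O\|_2=1$. The function $\|O_N\|_2^2$ is real-analytic in $h_y,\dots,h_{\ell+N}$, so by the claim it is less than $1$ almost everywhere. The Haar integral of $\|O_N\|_2^k$ over these variables thus decreases to $0$ as $k\to\infty$. By Dini's theorem, the convergence is uniform over the compact set of choices of $O$, of $h_1,\dots,h_\ell$, and of the gates $G_x$ involved. Choose $k$ so that the integral is at most $\kappa^{-N}/2$. Jensen's inequality then gives, for the actual distribution,
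\[
\E\big[\,\|O_N\|_2\ \big|\ h_1,\dots,h_\ell\,\big]\le2^{-1/k}\|O\|_2 .
\]
The operator $O_N\in\A_{[N+1,N+\ell]}$ is traceless and depends only on the $h_x$ with $x\le N+\ell$. We can therefore repeat the argument, shifted by $N$ in space and time. This gives $\E\|O_{mN}\|_2\le2^{-m/k}\|O\|_2$ for all $m$, and \eqref{eq:window} concludes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

After an even translation we may assume $Q\subset[1,\ell]$ with $\ell\le|Q|+1$. Let $O\in\A_Q$ be Hermitian and traceless. By Lemma~\ref{lem:decay}, $\E\Lambda(O)/\|O\|$ is bounded in terms of $\ell,d,\mathcal G,\kappa$. Condition on the gates with $x\ge1$, which determine $\Lambda(O)$, and apply Theorem~\ref{thm:half}.

Let $T_0$ be the last $T\ge2$ for which $\Theta_T(O)>C\Lambda(O)(\log T)^{-1/8}$, and let $T_0=2$ if there is none. Then $\mathbb P[T_0>T]\le d^\ell e^{-T}$ for $T\ge2$. Using $\Theta_T(O)\le\|O\|$ for $T\le T_0$, we get
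\[
\sup_{T\ge2}\,(\log T)^{1/8}\,\Theta_T(O)\le C\Lambda(O)+\|O\|(\log T_0)^{1/8}.
\]
The right-hand side has bounded mean. Let $C_Q$ be the sum of these bounds over the non-identity tensor products of the $\sigma_a$ in $\A_Q$. The coefficients of any $O\in\A_Q$ in this basis are at most $\|O\|$ in modulus, and $\Theta_T$ is a seminorm that vanishes on $\1$. This proves \eqref{eq:main}.

There are countably many intervals $Q$, so almost surely \eqref{eq:main} holds for all of them with $C_Q<\infty$. If $\omega\circ\alpha^k=\omega$, then $|\omega(O)-\tau(O)|\le k\,\Theta_{kT}(O)$ for every $T$ and every local $O$. Hence $\omega=\tau$. \qed

\subsection{Proof of Corollaries~\ref{cor:ring} and~\ref{cor:bath}}

For $t<\lfloor L/4\rfloor$ the light cone of $O$ does not reach the seam of the ring. Hence $\Theta_T^{(L)}(O)=\Theta_T(O)$ for $T\le\lfloor L/4\rfloor$. Longer times are covered by $\Theta^{(L)}_{T'}\le2\Theta^{(L)}_T$ for $T'\ge T$. For eigenvectors, the modulus of the matrix element of $O-\tau(O)\1$ between $\psi_i$ and $\psi_j$ is unchanged by the evolution. For $i=j$ it is therefore at most $\Theta^{(L)}_T(O)$. For $i\neq j$, polarisation expresses it through four expectation values in unit vectors, with coefficients of modulus $1/2$, so it is at most $2\Theta^{(L)}_T(O)$. Taking $T=\lfloor L/4\rfloor$ proves Corollary~\ref{cor:ring}.

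In Corollary~\ref{cor:bath}, the maps $\B_\pm$ are mutually adjoint Hilbert--Schmidt contractions of the traceless part of $\A_{[1,\ell]}$, which is finite-dimensional. If their spectral radius is less than $1$, then $\Lambda$ is finite on this space, and (ii) follows from Theorem~\ref{thm:half} and the Borel--Cantelli lemma. Otherwise $\B_-A=\tau_{\le0}\alpha(A)=e^{i\phi}A$ for some $A\neq0$. The orthogonal projection $\tau_{\le0}$ then preserves the norm of $\alpha(A)$, which gives (i). In case (i), $\Theta_T(A)$ is a positive constant, so (ii) fails.

Finally, $\det(\1-\B_-^{\ell+1}\B_+^{\ell+1})$, taken on traceless operators, is a real-analytic function of $U_1,\dots,U_\ell$ that vanishes in case (i). If all these gates are SWAPs, each qudit reaches the site $0$ within $\ell+1$ periods. Then $\B_+^{\ell+1}=0$ on traceless operators and the determinant equals $1$. Its zero set is therefore a null set. \qed

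\section{Discussion and possible extensions}
\label{sec:discussion}

The first two subsections contain further rigorous statements. The third lists questions that we have not settled.

\subsection{Perturbations that break dual unitarity}

Fix a realisation for which \eqref{eq:main} holds, and replace each $U_x$ by any unitary within distance $\varepsilon\le1/2$. The light cone of $O\in\A_Q$ up to time $T$ contains $O(T^2)$ gates, so $\Theta_T(O)$ changes by $O(T^2\varepsilon\|O\|)$. Choose $T=\lceil\varepsilon^{-1/4}\rceil$ and use $\Theta_{T'}\le2\Theta_T$. The perturbed circuit then obeys
\[
\limsup_{T\to\infty}\Theta_T(O)\le C'_Q\,\|O\|\,\big(\log(1/\varepsilon)\big)^{-1/8},
\]
with $C'_Q$ independent of the perturbation. All stationary states of all nearby circuits are thus close to $\tau$ on $Q$. This does not prove that the perturbed circuits are uniquely ergodic.

\subsection{The role of interactions and of disorder}

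Interactions are necessary. If all $G_x$ are SWAPs, one can polarise all right-moving qudits in a stationary way for any realisation of the disorder.

The exceptional set of realisations cannot be removed either. Let the $G_x$ be dual-unitary permutation matrices and let $h_x=(\1,\1)$ for all $x$. Choose one basis vector at the site $0$ for even times and one for odd times. Dual unitarity then determines, site by site, a configuration of the whole chain with the period of the drive. This is a stationary product state. Further exceptions are the scarred circuits of \cite{scars}. Theorem~\ref{thm:main} shows that arbitrarily weak on-site disorder removes all such states from an interacting circuit, and that no others appear.

\subsection{Rates and translation-invariant circuits}

We do not expect the rate in \eqref{eq:main} to be sharp. The logarithm arises because $k$ probes are only shown to reveal information of order $\log k$ about one variable $h_x$. In particular, the eigenstate bound in Corollary~\ref{cor:ring} is far weaker than the exponential one predicted by ETH and attained by the circuits of \cite{Tsuji}. Also, $C_Q$ has bounded mean at every position, but we do not bound its supremum over positions.

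The proof needs a new continuous random variable at every site. It leaves open whether a translation-invariant circuit can be uniquely ergodic. The inequalities \eqref{eq:chain1} and \eqref{eq:chain2} remain valid without disorder, and a classification of their cases of equality would be a natural first step.

\end{document}
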